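\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
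\newcommand{\cP}{\mathcal P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hU}{\widehat U}
\newcommand{\hX}{\widehat X}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Rational curves on cubics in five or more variables]{Counting rational curves on cubic hypersurfaces in five or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of degree $d$ rational curves through any two points of a smooth cubic hypersurface in $n\geq5$ variables over a finite field $\Fq$ of odd characteristic. This extends a theorem of M\^anz\u a\c teanu for $n\geq 10$, and the error term is uniform in both $d$ and $q$. In particular, the Manin--Peyre conjecture holds for rational curves on every smooth cubic threefold over $\Fq$, once $q$ is odd and exceeds an absolute constant.
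\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a finite field $k=\Fq$ of odd characteristic $p$, and a cubic form $F\in k[x_1,\dots,x_n]$ whose zero locus $X\subset\PP^{n-1}$ is smooth. Choose points $a,b\in X(k)$, represented by vectors $\mathbf a,\mathbf b\in k^n$. We are interested in
$$
N_{a,b}(d)=\#\left\{x\in k[t]^n: F(x)=0,\ x=\mathbf a+\dots+\mathbf b\,t^d\right\},
$$
which counts parametrised rational curves from $a$ to $b$, with common factors allowed. Comparing the numbers of unknowns and equations suggests the order of magnitude $q^{\hat\mu}$, where
$$
\hat\mu=(d-1)n-(3d-1).
$$
M\^anz\u a\c teanu \cite[Theorem 1.1]{Manz} obtained an asymptotic formula by the circle method when $n\geq10$, $p>3$, and one of $a,b$ lies off the Hessian. Her implied constant depends on $d$.

For a place $v$ of $k(t)$, let $k_v$ be the residue field and $q_v$ its cardinality. Put
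$$
\sigma_v=(1-q_v^{-1})\frac{\#X(k_v)}{q_v^{n-2}},
\qquad
\mathfrak S=\prod_{v\neq0,\infty}\frac{\sigma_v}{1-q_v^{3-n}}.
$$
Deligne's bound gives $\sigma_v=1+O(q_v^{1-n/2})$, so the product converges absolutely for $n\geq5$. Let $L_{a,b}$ be the number of linear subspaces of $X$ of dimension $n-4$ which are defined over $k$ and contain $a$ and $b$. This is zero for $n\geq7$.

\begin{theorem}\label{t:main}
Let $n\geq5$. There are constants $C,\delta,d_0>0$, depending only on $n$, such that the following holds. For any odd $q$, any smooth cubic hypersurface $X\subset\PP^{n-1}_k$, any $a,b\in X(k)$ and any $d\geq d_0$, we have
$$
N_{a,b}(d)=q^{\hat\mu}\left(\mathfrak S+q^2L_{a,b}+O\left(C^dq^{-\delta d}\right)\right).
$$
The implied constant depends only on $n$.
\end{theorem}

This is the full range of $n$ for such a formula. When $n=4$ the product $\mathfrak S$ diverges, and Manin's conjecture predicts an extra power of $d$. The factor $\mathfrak S=1+O(q^{2-n/2})$ is not displayed in \cite[Theorem 1.1]{Manz}, but up to normalisation it is the singular series of \cite[\S4]{Manz}.

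We can also prescribe jets at many points. Write $\Mor_d$ for the space of degree $d$ morphisms $\PP^1\to X$, and $m_d=(n-3)d+n-2$ for its expected dimension. Call a morphism \emph{linear} if its image lies in a linear subspace of $X_{\bar k}$ of dimension $n-4$.

\begin{theorem}\label{t:jets}
Keep the hypotheses of Theorem \ref{t:main}. Let $D\subset\PP^1_k$ be an effective divisor, possibly zero, with $\deg D\leq\delta d$, and let $\phi:D\to X$ be a $k$-morphism. The number of non-linear $y\in\Mor_d(k)$ with $y|_D=\phi$ is
$$
q^{m_d-(n-2)\deg D}\left(c_D+O\left(C^dq^{-\delta d}\right)\right),
\qquad
c_D=\frac{\prod_{v\in D}(1-q_v^{-1})}{1-q^{-1}}\prod_{v\notin D}\sigma_v .
$$
\end{theorem}

The linear morphisms form a thin subset of $X(k(t))$, and $c_0$ is the constant predicted by Peyre \cite{Peyre}. Letting $d\to\infty$, we obtain the following.

\begin{corollary}\label{c:manin}
Let $n\geq5$ and let $q>C^{1/\delta}$ be odd. The Manin--Peyre conjecture over $\Fq(t)$, including equidistribution, holds for the non-linear points of every smooth cubic hypersurface in $\PP^{n-1}_{\Fq}$.
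\end{corollary}

Two restrictions remain: we do not treat $p=2$, and for small fixed $q$ our error term exceeds the main term. We have not tried to optimise $\delta$, and for $n\geq10$ we do not claim a better exponent than that of \cite{Manz}.

We know of no earlier asymptotic formula for a smooth cubic threefold. Browning--Vishe \cite{BV} treat $n=8$ near a point off the Hessian, for all $q$ with $p>3$, and Glas--Hochfilzer \cite{GH} treat diagonal forms with $n\geq7$. The six-variable work of Browning--Glas--Wang \cite{BGW} depends on the Ratios Conjecture. For large $q$, the geometric treatment of the minor arcs by Sawin \cite{Sawin} and Hase-Liu \cite{HL} applies in every degree. For cubics it requires $n\geq8$ in the Fermat case and $n\geq13$ in general.

Letting $q\to\infty$ instead gives information about the moduli space. All of its components have at least the expected dimension, so Theorem \ref{t:jets}, the Lang--Weil estimate and spreading out give the next result, as in \cite[\S1]{Manz}.

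\begin{corollary}
Let $X\subset\PP^{n-1}$ be a smooth cubic hypersurface over an algebraically closed field of characteristic not $2$, with $n\geq5$. For any $a,b\in X$ and $d\geq d_0$, the space of non-linear $y\in\Mor_d$ with $y(0)=a$ and $y(\infty)=b$ is irreducible, of dimension $m_d-2(n-2)$.
\end{corollary}

Without the two points, irreducibility for $n\geq6$ is due to Coskun--Starr \cite{CS} over $\mathbb C$, and to Kitagawa \cite{Kit} for $p>3$, using dimension bounds of Glas \cite{Glas}.

Our proof combines a stable range in cohomology with a bound for Betti numbers, following the strategy of Ellenberg--Venkatesh--Westerland \cite{EVW}. We remove common factors by inclusion--exclusion, in the spirit of the homological sieve of Das--Lehmann--Tanimoto--Tosteson \cite{DLTT}. The main idea is to sieve the \emph{dualising complex} of the space of all polynomial solutions. This changes almost nothing on the coprime solutions. However, each term of the sieve becomes dual to ordinary cohomology in low degree, which we compute in Section \ref{s:main} from the Lefschetz theorem and the chord construction. For threefolds, dimension estimates just fail to control the tail of the sieve. The missing cancellation is found in Section \ref{s:error}, and comes from the monodromy of the six lines through a point.

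\section{Preliminaries}

From now on $n\geq5$. Implied constants, and constants called $C,\delta,\ve$, depend only on $n$ and may change from line to line. Geometric statements and cohomology groups are taken over $\bar k$, and $K=\bar k(t)$. We use the same letter for a projective point and a vector representing it. Let $\hX$ be the affine cone over $X$, and $X^*=\hX\setminus\{0\}$.

\subsection{Cubic hypersurfaces}
We have
$$
F(x+y)=F(x)+\nabla F(x).y+\nabla F(y).x+F(y).
$$
The second fundamental form on $T_yX$ is the quadratic form $\II(w)=\nabla F(w).y$. The Gauss map $\nabla F$ is finite on $X$, so hyperplane sections of $X$ have isolated singularities and are integral.

Call a linear subspace of $X$ \emph{large} if it has dimension $n-4$. There are none for $n\geq7$. For $n=6$ there are finitely many: the normal bundle of a plane is the kernel of a surjection $\cO(1)^3\to\cO(3)$, and so has no sections. For $n=5$ they form the Fano surface $\Phi$. This is smooth and projective, and its tangent bundle is isomorphic to the tautological subbundle of $\cO^5$ (see \cite{AK}). Thus linear forms on $\bar k^5$ give $1$-forms that generate $\Omega^1_\Phi$, and every map $\PP^1\to\Phi$ is constant.

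\begin{lemma}\label{l:six}
Let $n=5$. Over a dense open set $X^\circ\subset X$ the universal line is an \'etale cover of degree $6$, and no three of the six lines through a point are coplanar.
\end{lemma}

\begin{proof}
The lines through $y$ are cut out in $\PP(T_yX)$ by the conic $\II$ and a cubic. Let $T$ be the symmetric trilinear form with $T(x,x,\cdot)=2\nabla F(x)$. Suppose that $\II$ is everywhere degenerate. Then near a general $y$ there is a vector $w=w(y)$ in the tangent hyperplane, not proportional to $y$, with $T(y,w,\cdot)=0$. Differentiating along a tangent vector $u$ and evaluating at $w$ gives $T(u,w,w)=0$. Hence $\nabla F(w)=c\nabla F(y)$ for a scalar $c$, and $\nabla F(w+\theta y)=(c+\theta^2)\nabla F(y)$. So the tangent hyperplane contains a zero of $\nabla F$.

Such zeros avoid $X$, so they are finite in number and exist only if $p=3$. One of them lies on all the tangent hyperplanes, whence $F=x_1^3+G(x_2,\dots,x_5)$ in suitable coordinates. By smoothness and Euler's identity, $dG$ is a nowhere vanishing section of $\Omega^1_{\PP^3}(3)$. This is impossible, since that bundle has $c_3=5$.

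Thus the conic is smooth for general $y$. The Gauss map is then generically unramified, and so birational onto its image by biduality. If the universal line is not \'etale over $X$ at a point of a line $L$, then the partial derivatives of $F$ span only a pencil on $L$, and the Gauss map is two-to-one on $L$. Such lines cannot cover $X$.
\end{proof}

\begin{lemma}\label{l:inc}
Let $\Lambda\subset X$ be a linear subspace of positive dimension. The equations $\nabla F(z).P=\nabla F(P).z=0$ define a set of codimension $2$ in $\{(z,P)\}=\Lambda\times X$.
\end{lemma}

\begin{proof}
The first equation defines an irreducible set, whose fibres over $\Lambda$ are integral hyperplane sections. Suppose that the second holds on it. For each $z$, the quadric $\nabla F(P).z$ then contains the whole hyperplane. So it is divisible by the irreducible form $\nabla F(z).P$, and comparing degrees in $z$ shows that it is zero. Thus two independent partial derivatives of $F$ vanish identically. The other $n-2$ have a common zero on $X$, a contradiction.
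\end{proof}

For a line $L\subset X$, let $\Delta_L(P)$ be the resultant of these two forms in $z\in L$. It is a quintic which does not vanish identically on $X$, but vanishes on each line of $X$ that meets $L$. If $\Delta_L(P)\neq0$, the plane spanned by $L$ and $P$ therefore cuts $X$ in $L$ and a smooth conic through $P$.

\subsection{Cohomology}
We use $\Ql$-coefficients, with $\ell\neq p$. Write ${}^pD^{\geq\nu}$ for the complexes in perverse degrees at least $\nu$. The following facts are in \cite[\S\S2.2, 4.1]{BBD}. The class ${}^pD^{\geq\nu}$ is preserved by $Rj_*$ for an immersion $j$, and restriction to a hypersurface sends it to ${}^pD^{\geq\nu-1}$. If $\cK\in{}^pD^{\geq\nu}$, then $\cH^i(\cK)=0$ for $i<\nu-\dim\supp\cK$. On an affine variety we also have $H^i_c(\cK)=0$ for $i<\nu$.

Suppose that $U$ is locally cut out by $N-\nu$ equations in a smooth variety of dimension $N$. Then lisse sheaves on $U$ lie in ${}^pD^{\geq\nu}$. Dually, the dualising complex $\omega_U$ satisfies
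\begin{equation}\label{e:supp}
\dim\supp\cH^j(\omega_U)\leq-\nu-j.
\end{equation}
For any locally closed $S\subset U$ and any sheaf $\cK$ on $S$, it follows that
\begin{equation}\label{e:codim}
H^i_c(S,\omega_U\otimes\cK)=0\qquad\text{for }i>\dim S-\nu.
\end{equation}

We use Deligne's bounds for weights \cite{WeilII}, and the following case of a theorem of Katz \cite[Theorem 12]{Katz}. Let $Z\subset\mathbb A^N$ be defined by $M$ equations of degree at most $3$, and let $\cL$ be the Kummer sheaf of a polynomial of degree at most $2$ that is invertible on $Z$. Then
\begin{equation}\label{e:katz}
\sum_i\dim H^i_c(Z,\cL)\leq C^{N+M}.
\end{equation}
We also use the B\'ezout bound: an affine variety of dimension $e$, whose components have total degree $\Delta$, has at most $\Delta q^e$ points with coordinates in $k$.

Let $\Conf_r$ and $\PConf_r$ denote unordered and ordered configuration spaces.

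\begin{lemma}\label{l:conf}
Let $\cF$ be a complex in degrees at most $1$ on a smooth curve $V$, with $H^3_c(V,\cF)=0$. Then $H^i_c(\PConf_rV,\cF^{\boxtimes r})=0$ for $i>5r/2$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_r\geq1$, with exactly $g$ of them equal to $1$. We claim that $\boxtimes_i\cF^{\otimes b_i}$ has no cohomology above degree $\sum_i(b_i+2)-g/2$. This is trivial if $g=0$. Otherwise we may take $b_r=1$. Now $\PConf_r$ is the complement of $r-1$ disjoint copies of $\PConf_{r-1}$ in $\PConf_{r-1}\times V$. On each copy two of the $b_i$ merge, and $g$ drops by at most $2$. The claim follows by induction from the K\"unneth formula and the excision sequence.
\end{proof}

\section{The space of polynomial solutions}

Let $Q_d\subset\PP(H^0(\PP^1,\cO(d))^n)$ be defined by the $3d+1$ equations $F(x)=0$. Each component has dimension at least $m_d$. Any $x\in Q_d$ factors as $x=gy$, with $g$ a binary form and $y\in\Mor_{d-\deg g}$. The zeros of $g$ are the \emph{base points} of $x$, and we call $x$ linear if $y$ is. The linear points form a closed set of dimension at most $2+(n-3)(d+1)-1=m_d$.

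Let $\lambda(y)$ be the least degree of a summand of $y^*T_X$. If $\lambda(y)\geq\deg \Sigma-1$ for an effective divisor $\Sigma$, then restriction of morphisms to $\Sigma$ is smooth at $y$. We say that $x=gy$ is \emph{$\eta$-regular} if
$$
\deg g\leq\eta\qquad\text{and}\qquad\lambda(y)\geq4\eta.
$$

\subsection{Linear solutions}
Fix distinct points $\tau_1,\dots,\tau_l\in\PP^1$, with $2l\leq d$. Call $(x,P)\in Q_d\times X^l$ \emph{admissible} if, for each $i$, the vector $x(\tau_i)$ is a multiple of $P_i$, and
$$
x(\tau_i)=0\quad\Longrightarrow\quad\nabla F(P_i).x'(\tau_i)=\nabla F(x'(\tau_i)).P_i=0.
$$
Any limit of admissible pairs with all $x(\tau_i)\neq0$ is admissible. Indeed, if $x=\theta P_i+z_1(t-\tau_i)+z_2(t-\tau_i)^2+\cdots$ with $\theta\neq0$, then $F(x)=0$ implies the closed conditions
$$
\nabla F(P_i).z_1=0,\qquad\nabla F(z_1).P_i+\theta\,\nabla F(P_i).z_2=0.
$$
Call $P$ \emph{generic} if no quintic section of $X$ contains $l/4$ or more of the $P_i$.

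\begin{lemma}\label{l:adm}
\textup{(i)} The admissible pairs for which $x$ lies in a large subspace missing at least $\eta$ of the $P_i$ form a set of dimension at most $m_d-\eta$.

\textup{(ii)} For fixed generic $P$, the linear $x$ with $(x,P)$ admissible form a set of dimension at most $m_d-(n-2)l-l/4$. Each of them vanishes at some $\tau_i$.
\end{lemma}

\begin{proof}
Fix a large subspace $\Lambda$. For $x$ in $\Lambda$, the pairs $(x(\tau_i),x'(\tau_i))$ range independently over vector spaces of dimension $2(n-3)$. So we may count at each $\tau_i$ separately.

The admissible triples $(x(\tau_i),x'(\tau_i),P_i)$ with $P_i\in\Lambda$ have dimension at most $2(n-3)$. Those with $P_i\notin\Lambda$ have $x(\tau_i)=0$, and by Lemma \ref{l:inc} their dimension is at most $\max\{n-2,2n-7\}=2(n-3)-1$. This proves (i).

For (ii), choose a line $L\subset\Lambda$. A fixed $P_i$ always imposes at least $n-4$ conditions. If $\Delta_L(P_i)\neq0$ it forces $x(\tau_i)=0$ and imposes two conditions on $x'(\tau_i)$, making $n-1$ in all. Finally, $\frac34(n-1)+\frac14(n-4)=n-2+\frac14$.
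\end{proof}

\subsection{Non-free curves}
Results like the next one are due to Lehmann--Riedl--Tanimoto \cite{LRT} in characteristic zero, and to Browning--Sawin \cite{BS} in many variables. Here we have to allow for inseparable families.

\begin{proposition}\label{p:free}
There exists $\ve>0$ such that the following hold for all integers $1\leq\eta\leq\ve d$.

\textup{(i)} The non-linear $y\in\Mor_d$ with $\lambda(y)\leq\eta$ have dimension at most $m_d-\eta$.

\textup{(ii)} The non-linear $x\in Q_d$ which are not $\eta$-regular have dimension at most $m_d-\eta$. Moreover, $\dim Q_d=m_d$.
\end{proposition}

For a given $n$, part (i) implies part (ii). Indeed, (i) gives $\dim\Mor_e\leq m_e$ for $e\geq1/\ve$. So the $x$ with $\deg g=j$ have dimension at most $m_d-(n-4)j$, or at most $d+O(1)$. This deals with $j>\eta$. For $j\leq\eta$ we apply (i) to $y$, with $4\eta$ in place of $\eta$, and decrease $\ve$.

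We first prove (i) for threefolds.

\begin{lemma}\label{l:line}
Let $n=5$, let $y\in\Mor_d$ be non-linear, and let $\cO(e)\subset y^*T_X$. Then $e\leq3d/2$. If $\II$ vanishes on $\cO(e)$, then $e\leq d$.
\end{lemma}

\begin{proof}
The form $\II$ gives a map $\cO(2e)\to\cO(3d)$. If it vanishes, then $F$ gives a map $\cO(3e)\to\cO(3d)$. If both vanish, then $y$ lies on a $K$-line of $X$. This line is constant, since $\Phi$ contains no rational curve.
\end{proof}

\begin{lemma}\label{l:plane}
Let $n=5$ and $1\leq\eta\leq\ve d$. Let $Z\subset\Mor_d$ be a smooth irreducible variety of non-linear maps, with $\dim Z\geq2d-\eta$. Suppose that for every $y\in Z$ the subsheaf $\cG\subset y^*T_X$ generated by $T_yZ$ has rank at most $2$. Then for general $y$ we have
$$
\cG=\cO(e_1)\oplus\cO(e_2),\qquad e_1\geq e_2\geq d-O(\eta),
$$
and $c.y=0$ for some non-zero $c\in\bar k[t]^5$ of degree $O(\eta)$.
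\end{lemma}

\begin{proof}
Since $h^0(\cG)\geq\dim Z$, Lemma \ref{l:line} shows that $\cG$ has rank $2$, with $e_1+e_2\geq2d-O(\eta)$. Let $\Pi\subset\PP^4_K$ be the plane spanned by $y$ and $\cG$. Its annihilator is a subbundle $\cO(-\gamma_1)\oplus\cO(-\gamma_2)$ of $\cO^5$, with $\gamma_1\geq\gamma_2\geq0$. The Euler sequence gives
\begin{equation}\label{e:gamma}
\gamma_1+\gamma_2\leq3d-e_1-e_2\leq d+O(\eta).
\end{equation}

Let $c$ be a vector of degree $\gamma$ which annihilates $\Pi$. Choose representing vectors for the points $\tilde y\in Z$ near $y$. The function $\tilde y\mapsto c.\tilde y$ vanishes to second order at $y$. Its quadratic term $\beta_c$ is a form on $T_yZ\otimes\cO$ with values in $\cO(d+\gamma)$. As $y$ is general, the differential of the evaluation map $Z_K\to X_K$ has constant rank near $y$. Each vector in its kernel extends to a vector field in the kernel, which kills $c.\tilde y/\tilde y_i$ identically, for any non-zero coordinate $y_i$. Differentiating once more shows that this vector is in the radical of $\beta_c$. Since $p$ is odd, we obtain
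$$
\beta_c\in H^0\left(\Sym^2(\cG^\vee)\otimes\cO(d+\gamma)\right).
$$
This form is $K$-linear in $c$, and it equals $-\II$ for $c=\nabla F(y)$.

If $\II$ is non-zero on $\cO(e_1)$, then so is $\beta_c$ for one of the two generators $c$, and $2e_1\leq d+\gamma_1$. Otherwise $e_1\leq d$. In both cases $e_1\leq d+O(\eta)$, and so $e_2\geq d-O(\eta)$. If some $\beta_c$ is non-zero, then $\gamma_1\geq2e_2-d$, and \eqref{e:gamma} gives $\gamma_2=O(\eta)$, as required.

Suppose finally that all $\beta_c$ vanish for general $y$. Their polar forms describe the differential of $y\mapsto\Pi$, which therefore vanishes on $Z_K$. Take affine coordinates $z_1,z_2$ on $\Pi$ from among the standard ones. Then $F|_\Pi$ is a polynomial $f(z_1,z_2)$ whose coefficients have zero differential on $Z_K$. We have $f(z_1(y),z_2(y))=0$, and $dz_1(y),dz_2(y)$ are independent. Differentiating repeatedly, we see that all partial derivatives of $f$ vanish at $y$. Hence $f=0$, or else $p=3$ and $f$ is the cube of a linear polynomial. The first is impossible, as $X$ contains no plane. In the second case $y$ lies on a line of $X$ defined over a purely inseparable extension of $K$. This is again a rational function field, so $y$ is linear, a contradiction.
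\end{proof}

\begin{proof}[Proof of Proposition \ref{p:free} for $n=5$]
Suppose that (i) fails. Fixing the values of the maps at $\eta+1$ points leaves a family of dimension at least $2d-O(\eta)$. Its tangent vectors vanish at these points, so they map to zero in the summand $\cO(\lambda(y))$. Lemma \ref{l:plane} therefore applies to this family, and to its subfamilies of codimension $O(\eta)$. The vector $c$ has $O(\eta)$ parameters, so we may pass to a subfamily $Z$ on which it is fixed. Applying the lemma again, we find that $Z_K$ maps to the integral cubic surface $S=X_K\cap\{c.x=0\}$, that this map is smooth at a general $y$, and that $e_2\geq d-O(\eta)$.

We finish with an infinitesimal form of the determinant method of Heath-Brown \cite{HB}. Choose $19$ cubic monomials which are $K$-linearly independent on $S$. Filter the trivial bundle that they span by the order of vanishing at the smooth point $y\in S(K)$. Taking leading terms along $Z$ embeds the $j$th graded piece in $\Sym^j(\cG^\vee)\otimes\cO(3d)$. If it has rank $r_j$, then $r_j\leq j+1$ and its degree is at most $r_j(3d-je_2)$. Since $\sum r_j=19$, we have $\sum jr_j\geq2+6+12+20+20=60$. The degrees sum to zero, so $60e_2\leq57d$. This is a contradiction for small $\ve$.
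\end{proof}

\begin{proof}[Proof of Proposition \ref{p:free} for $n\geq6$]
We use induction on $n$. Let $X'=X\cap H$ be a smooth hyperplane section. Its space $Q_d'$ is cut out of $Q_d$ by $d+1$ linear equations, and has expected dimension $m_d'=m_d-d-1$. In particular $\dim Q_e\leq m_e+O(1)$ for all $e$.

Suppose that $Z$ is an irreducible family violating (i). The maps that are not birational onto their image have dimension at most $\max\{2d,(n-3)d/2\}+O(1)$. The maps to $X\cap\PP^{n-4}$, for varying $\PP^{n-4}\not\subset X$, have dimension at most $(n-4)d+O(1)$, by finite projection to $\PP^{n-5}$. So a general $y\in Z$ is birational onto a curve whose span has dimension at least $n-3$.

A general $H$ meets this curve in $d$ distinct points, among which $n-3$ are linearly independent. The monodromy group permutes the $d$ points transitively and preserves independence. Averaging over it shows that any $\PP^{n-5}$ misses at least $d/(n-3)$ of them. We may therefore choose $\eta$ disjoint independent $(n-3)$-tuples among them. Call these points $y(\tau_1),\dots,y(\tau_l)$, with $l=(n-3)\eta$. Let $B\subset X'^l$ be the open set on which all $\eta$ tuples stay independent. For $P\in B$, each large subspace of $X'$ misses at least $\eta$ of the $P_i$.

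Impose on $Z$ the $l$ conditions that the $\tau_i$ map into $H$, and take a component through $y$. Let $\Gamma\subset Q_d\times B$ be the closure of the graph of evaluation on it. The fibre of $\Gamma\to B$ through $y$ is projective, of dimension greater than $d+1$. On $\Gamma$, the condition $x\in Q_d'$ consists of only $d+1-l$ linear equations. So it defines a non-empty set $\Gamma'$ with
$$
\dim\Gamma'\geq\dim Z-d-1>m_d'-\eta,
$$
consisting of admissible pairs for $X'$. Put $\eta'=n^2\eta$. By Lemma \ref{l:adm}(i), the pairs with $x$ linear on $X'$ have dimension at most $m'_d-\eta$. By induction, those with $x$ non-linear and not $\eta'$-regular have dimension at most $m_d'-\eta'+(n-3)l\leq m_d'-\eta$. Hence the closure of $Z$ contains a point $x=g\tilde y$ which is $\eta'$-regular on $X'$. The normal bundle sequence of $X'\subset X$ then gives, on $X$,
\begin{equation}\label{e:contra}
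\lambda(\tilde y)\geq\min\{4\eta',d-\eta'\}>\eta+\deg g.
\end{equation}

On the other hand, let $y\in\Mor_e$. Wedging with $\nabla F(y)$ identifies the sections of $y^*\Omega^1_X\otimes\cO(j)$ with the alternating forms $\xi$ on $\bar k^n$, with coefficients in $H^0(\cO(e+j))$, such that $\xi(y,\cdot)=0$ and $\xi\wedge\nabla F(y)=0$. The existence of a non-zero such $\xi$ of degree $d+\eta$ is a closed condition on $Q_d$. It holds on $Z$, and hence at $x$. Thus $\lambda(\tilde y)\leq\eta+\deg g$, contrary to \eqref{e:contra}.
\end{proof}

\subsection{Local structure at the base points}
We next show that different base points contribute independently to the singularities of $Q_d$. The local models are variants of those used by Drinfeld \cite{Dr} to prove the Grinberg--Kazhdan theorem.

For $j\geq0$ and a monic polynomial $\pi$, let $\cM_{j,\pi}$ be the scheme of tuples $(h,w,\xi)$ of the following kind. The polynomials $h,w$ are monic of degrees $j,2j$. The coordinate $\xi_1$ is a residue modulo $w\pi$, the coordinates $\xi_2,\dots,\xi_{n-1}$ are residues modulo $w^2\pi$, and $\xi_n=h$. They satisfy
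$$
\partial_1F(\xi)\equiv0\bmod w,\qquad F(\xi)\equiv0\bmod w^2\pi.
$$
The first congruence makes the second well defined.

Let $x^0=gy\in Q_d$, and let $S\subset\PP^1$ be a finite set containing its base points. For $\tau\in S$, put $j_\tau=\ord_\tau g$ and choose an integer $e_\tau\geq0$. Choose coordinates, depending on $\tau$, in which $\tau\neq\infty$ and $y_n(\tau)\,\partial_1F(y(\tau))\neq0$. Put $\pi_\tau=(t-\tau)^{e_\tau}$.

Let $\widetilde Q$ parametrise $x\in Q_d$ together with monic factors $h_\tau\mid x_n$ and $w_\tau\mid\partial_1F(x)$, of degrees $j_\tau$ and $2j_\tau$, whose cofactors are coprime to $h_\tau w_\tau\pi_\tau$. By Hensel's lemma $\widetilde Q$ is \'etale over $Q_d$. We lift $x^0$ to it by taking powers of $t-\tau$. The vectors $\xi=h_\tau x/x_n$ define a morphism
\begin{equation}\label{e:model}
\widetilde Q\longrightarrow\prod_{\tau\in S}\cM_{j_\tau,\pi_\tau}.
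\end{equation}

\begin{lemma}\label{l:model}
If $\lambda(y)\geq\sum_\tau(3j_\tau+e_\tau)$, then \eqref{e:model} is smooth at $x^0$.
\end{lemma}

\begin{proof}
Let $R$ be an Artinian local $\bar k$-algebra, and $I$ an ideal killed by its maximal ideal. Suppose that we have a deformation of $x^0$ over $R/I$, and a lift of its image under \eqref{e:model} to $R$. We seek a compatible lift of the pair consisting of the line bundle and its $n$ sections. Such pairs have no automorphisms, and $\cO(d)$ is rigid, so we may construct the lift locally on $\PP^1$ and glue.

Away from $S$, local lifts exist and form a torsor under $I\otimes y^*T_X$. Near $\tau$, lift $\xi$ so that it has the prescribed residues and $\xi_n=h$. Then $F(\xi)$ vanishes modulo $I$ and modulo the monic polynomial $w^2\pi$, so it lies in $Iw^2\pi$. Since $\partial_1F(\xi)$ is a unit times $w$, we can arrange $F(\xi)=0$ by adding an element of $Iw\pi$ to $\xi_1$. All other solutions arise by adding arbitrary elements of $Iw^2\pi$ to $\xi_2,\dots,\xi_{n-1}$, which determines the change in $\xi_1$.

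The functions $x_i/x_n=\xi_i/h$, for $2\leq i\leq n-1$, are local coordinates on $X$ at $y(\tau)$. So the local lifts form a torsor under $I\otimes y^*T_X(-\sum_\tau(3j_\tau+e_\tau)\tau)$. This sheaf has no $H^1$.
\end{proof}

\section{The sieve}\label{s:sieve}

Let $D,\phi$ be as in Theorem \ref{t:jets}. For Theorem \ref{t:main} we take $D=[0]+[\infty]$ and $\phi=(a,b)$, and we also need a twist. In that case write $x(0)=\theta_0\mathbf a$ and $x(\infty)=\theta_\infty\mathbf b$, and put $\kappa(x)=\theta_0/\theta_\infty$. Let $\cL$ be the Kummer sheaf with trace function $\chi\circ\kappa$, for a character $\chi$ of $k^*$. In all other cases $\chi$ and $\cL$ are trivial.

Assume that $d$ is large. With $\ve$ as in Proposition \ref{p:free}, let $s$ be the largest multiple of $20$ for which $10ns\leq\ve d$. We put
$$
\eta=10ns,\qquad l=8s,\qquad r_0=s/4,
$$
and we assume that $\deg D\leq s/n$. From now on, regular means $\eta$-regular.

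The linear solutions are too numerous to be ignored, even as limits of non-linear ones. We keep away from them by imposing auxiliary conditions. Fix a closed point $A\in\PP^1_k$ of degree $l$, and a point $P\in X(k_A)$ whose $l$ conjugates form a generic tuple. Let $U_d\subset Q_d$ consist of the $x$ which have no base point on $A+D$ and which restrict there to $P$ and $\phi$. It is locally cut out by the expected number of equations, so \eqref{e:supp} and \eqref{e:codim} apply with
$$
\nu=\nu_d=m_d-(n-2)(l+\deg D).
$$

\begin{lemma}\label{l:bad}
Let $e\geq d$. Then $U_e$ has no linear point. The points of the closure of $U_e$ in $Q_e$ which are not regular form a set of dimension at most $\nu_e-s$.
\end{lemma}

\begin{proof}
For $x$ in the closure, $(x,P)$ is admissible. Lemma \ref{l:adm}(ii) gives the first claim, and bounds the dimension of the linear points by $m_e-(n-2)l-2s$. Proposition \ref{p:free}(ii) gives the bound $m_e-\eta$ for the others.
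\end{proof}

Write $U=U_d$, let $\hU$ be the punctured affine cone over it, and let $j:\hU^\circ\to\hU$ be the open set of vectors without base points. Put $V=\PP^1\setminus(A\cup D)$ and $\Omega=\omega_{\hU}\otimes\cL$. The regular part of $\hU^\circ$ is smooth of dimension $\nu+1$. So Lemma \ref{l:bad} and \eqref{e:codim} give
\begin{equation}\label{e:smooth}
H^i_c(\hU^\circ,\Omega)\cong H_c^{i+2\nu+2}(\hU^\circ,\cL)(\nu+1)\qquad\text{for }i>1-s.
\end{equation}

Let $\mathcal B$ be the direct image of $\Ql$ under the finite map $\{(\tau,x):x(\tau)=0\}\to\hU$. Its stalk at $x$ is the space of functions on the set of base points. Wedging with the function $1$ gives a resolution $j_!\Ql\to\bigwedge^\bullet\mathcal B$, which is the sheaf version of M\"obius inversion. We truncate it to
$$
0\to j_!\Ql\to\Ql\to\mathcal B\to\dots\to\textstyle\bigwedge^{r_0-1}\mathcal B\to\cK\to0,
$$
where $\cK\subset\bigwedge^{r_0}\mathcal B$ is the image of the next differential. Tensoring with $\Omega$ yields a spectral sequence
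\begin{equation}\label{e:ss}
E_1^{r,i}\Longrightarrow H_c^{r+i}(\hU^\circ,\Omega),
\qquad
E_1^{r,i}=
\begin{cases}
H^i_c(\Conf_rV,\sgn\otimes\cP_r),&0\leq r<r_0,\\
H^i_c(\hU,\Omega\otimes\cK),&r=r_0.
\end{cases}
\end{equation}
Here $\cP_r$ is the direct image with compact support whose stalk at a reduced divisor $g$ is $R\Gamma_c(\{x\in\hU:g\mid x\},\Omega)$.

\section{The main term}\label{s:main}

In this section we evaluate the terms of \eqref{e:ss} with $r<r_0$. For a set $T\subset V(\bar k)$ with $\#T\leq r_0$, let $U_{e,T}\subset U_e$ be the open set with no base point in $T$. Fix a point $\tau_*\in V\setminus T$. Multiplication by a linear form vanishing at $\tau_*$ identifies $U_{e-1,T}$ with the subset $x(\tau_*)=0$ of $U_{e,T}$.

\begin{lemma}\label{l:stable}
For every $e>d$, the map $H^i(U_{e,T},\cL^{-1})\to H^i(U_{e-1,T},\cL^{-1})$ is an isomorphism for $i\leq s-O(1)$. The same holds for the punctured cones.
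\end{lemma}

\begin{proof}
Let $f$ be the immersion of $U_{e,T}$ in its ambient projective space. Let $\iota$ be the inclusion of the linear subspace $x(\tau_*)=0$, and $f'$ the immersion of $U_{e-1,T}$ in this subspace. We have $Rf_*\cL^{-1}\in{}^pD^{\geq\nu_e}$. The subspace is cut out by $n$ hyperplanes, each with affine complement, so restricting to it preserves the cohomology of $Rf_*\cL^{-1}$ in degrees below $\nu_e-n$. It remains to consider the base change map
$$
\iota^*Rf_*\cL^{-1}\longrightarrow Rf'_*\cL^{-1},
$$
whose cone lies in ${}^pD^{\geq\nu_e-n-1}$.

We claim that this map is an isomorphism at each regular point. Apply Lemma \ref{l:model} with $\sum e_\tau\tau=A+D+T+\tau_*$, which has degree at most $\eta$. The condition $x(\tau_*)=0$ is pulled back from the factor of \eqref{e:model} at $\tau_*$. The set $U_{e,T}$ is pulled back from the product of the other factors. So is $\kappa$, up to an invertible function on $\widetilde Q$. The claim now follows from smooth base change and the K\"unneth formula for direct images \cite[Th.~finitude, 1.9]{SGA}.

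By Lemma \ref{l:bad}, the cone has support of dimension at most $\nu_e-s$. It therefore lies in ordinary degrees at least $s-n-1$, which proves the first statement. The second follows from the Gysin sequence.
\end{proof}

We may thus let the degree tend to infinity, where we are free to use maps that raise it. For the next lemma, choose the coordinate $t$ so that $\tau_*=\infty$. Let $\Sigma\neq0$ be an effective divisor on $\mathbb A^1$, and put $J=\Mor(\Sigma,X^*)$, a smooth irreducible variety. Let $Y$ be the space of $x\in\bar k[t]^n$ with $F(x)=0$ and no base point on $\Sigma$. It is a union of varieties, filtered by degree, and it maps to $J$. For a variety $B\to J$ put $Y_B=Y\times_JB$. By the homology of $Y_B$ we mean the direct limit of the duals of the cohomology groups of its finite stages.

The following is a relative of Gaitsgory's contractibility theorem \cite{Gai}. Its proof uses the composition law on a cubic studied by Manin \cite{Manin}.

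\begin{lemma}\label{l:limit}
For every $B\to J$, the map $H_*(Y_B)\to H_*(B)$ is an isomorphism.
\end{lemma}

\begin{proof}
Maps in a connected algebraic family agree on homology, and we call them homotopic. If a polynomial $u\equiv1\bmod\Sigma$ depends algebraically on $x$, then $x\mapsto ux$ is homotopic to the identity, through $1+\theta(u-1)$. Hence rescaling a map $B\to J$ by units on $\Sigma$ does not change the homotopy type of $Y_B$ over $B$. We carry out such rescalings using polynomials of degree less than $\deg\Sigma$.

\emph{Step 1: local triviality.} The third point of $X$ on the line through $x$ and $z$ is
$$
x\circ z=\alpha x-\beta z=-z\circ x,\qquad\alpha=\nabla F(z).x,\quad\beta=\nabla F(x).z.
$$
Call $x,z$ \emph{transverse} if $\alpha,\beta$ are units on $\Sigma$. Replacing $x$ by $x\circ z$ replaces $(\alpha,\beta)$ by $(\alpha^2,-\alpha^2\beta)$. So the new pair is transverse, and $(x\circ z)\circ z=\alpha^3x$. Thus, if $z:B\to Y$ is transverse to $B\to J$, then $x\mapsto x\circ z$ is a homotopy equivalence over $B$.

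Since $X$ contains a smooth conic, $Q_e$ has non-linear points for $e\geq2$. By Proposition \ref{p:free}(ii) there are then morphisms with $\lambda$ arbitrarily large. So $Y\to J$ has \'etale local sections over a dense open set. Given a point of $J$, choose a general $c\in J$. On an \'etale neighbourhood $B$ of the given point we can find $z(b)\in Y$ restricting to $c\circ b$ on $\Sigma$. Since $b\circ(c\circ b)$ is a unit multiple of $c$, we get a homotopy equivalence
\begin{equation}\label{e:triv}
Y_B\simeq B\times Y_c
\end{equation}
over $B$, which persists under base change. In particular all fibres of $Y\to J$ are equivalent. By descent along an \'etale cover, it suffices to show that one fibre has the homology of a point.

\emph{Step 2: reduction to reduced $\Sigma$.} Take the fibre $x\equiv y_0\bmod\Sigma$, where $y_0\in X^*$ is constant. Choose a polynomial $\varphi$ that is congruent to the constant $\tau$ modulo the part of $\Sigma$ at $\tau$, for each $\tau\in\Sigma$. Substituting $(1-\theta)t+\theta\varphi(t)$ for $t$ preserves both this fibre and the corresponding one for $\Sigma_{\mathrm{red}}$. At $\theta=1$ it maps the latter into the former. So the two are equivalent, and we may assume that $\Sigma$ is reduced.

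\emph{Step 3: connectedness.} For large $e$, the scheme $Q_e$ is a complete intersection. Each subset $x(\tau)=0$ is a copy of $Q_{e-1}$, of codimension $n-3\geq2$. Hartshorne's connectedness theorem \cite{Har} shows that $Y$ is connected. By \eqref{e:triv}, the connected components of the fibres form a locally constant sheaf of sets on $J$. By rescaling, it descends to $X^\Sigma$. This variety is smooth and simply connected, so the sheaf is constant. Hence the fibres are connected.

\emph{Step 4: higher homology.} Choose a line $L\subset X$ and a point $y_0$ with $\Delta_L(y_0)\neq0$. The map $z\mapsto y_0\circ z$ identifies $L$ with the smooth residual conic through $y_0$. The lines through a general point $c\in L$ define an involution of the conic, and so an involution $z\mapsto\bar z$ of $L$. For general $z\in L$, the formula
$$
\Theta_z(x,\tilde x)=(x\circ z)\circ(\tilde x\circ\bar z)
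$$
involves only transverse pairs. After rescaling, it defines a map $\Theta_z:Y_{y_0}\times Y_{y_0}\to Y_c$, which is an equivalence in each variable separately. These maps form a connected family, and $\Theta_{\bar z}(x,\tilde x)=\Theta_z(\tilde x,x)$.

Suppose that $i>0$ is minimal with $H=H_i(Y_{y_0})\neq0$. Then $H_i(Y_{y_0}\times Y_{y_0})=H\oplus H$, and $\Theta_z$ induces the same isomorphism $\gamma$ on both summands. So $x\mapsto\Theta_z(x,x)$ induces $2\gamma$. But $x\circ z$ and $x\circ\bar z$ lie in the plane spanned by $x$ and $L$, so the line joining them meets $X$ again on $L$. Thus $x\mapsto\Theta_z(x,x)$ factors through the space of polynomial vectors in the cone over $L$ which equal $c$ on $\Sigma$. This is an affine space. Hence $2\gamma=0$, a contradiction.
\end{proof}

Let $G$ be the variety of lifts of $(P,\phi)$ to a map $A+D\to X^*$. It is a torsor under the units on $A+D$, and $\cL$ is pulled back from it. Apply Lemma \ref{l:limit} with $\Sigma=A+D+T$ to the Kummer cover of $B=G\times(X^*)^T$ that trivialises $\cL$, and take an isotypic part. Together with Lemma \ref{l:stable}, this shows that evaluation induces isomorphisms
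\begin{equation}\label{e:lef}
H^i(G\times(X^*)^T,\cL^{-1})\cong H^i(\hU_{d,T},\cL^{-1})\qquad\text{for }i\leq s-O(1).
\end{equation}

Let $W$ be the stalk of $\omega_{\hX}$ at the vertex. Since $\hX$ is a cone, $H^{-i}(W)$ is dual to the reduced cohomology $\widetilde H^{i-1}(X^*)$. As $X^*$ is smooth, $H^j(W)$ has weights at most $j+1$. The trace of the Frobenius of $k_v$ on $W$ is $1-\sigma_v$, because $R\Gamma_c(\hX,\omega)=\Ql$. The constant complex $R\Gamma_c(G,\omega_G\otimes\cL)\otimes W^{\otimes r}$ on $\PConf_rV$ descends, by permuting the factors, to a complex $\cP'_r$ on $\Conf_rV$. Put
$$
\Xi_r=\left[R\Gamma_c(\Conf_rV,\sgn\otimes\cP_r')\right].
$$
Here brackets denote the alternating formal sum of the Frobenius eigenvalues. The \emph{leading part} of such a sum consists of the eigenvalues of weight greater than $-s/10$.

\begin{proposition}\label{p:main}
Let $r<r_0$. If $r+i\geq-s/10$, then $E_1^{r,i}$ has weights at most $r+i$. The sum of $(-1)^i[E_1^{r,i}]$ over these $i$ has the same leading part as $\Xi_r$.
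\end{proposition}

\begin{proof}
Let $g$ be a point of $\Conf_rV$ over a finite field, with set of zeros $T$. The stalks of $\cP_r$ and $\cP'_r$ at $g$ are dual to the cohomology of $\cL^{-1}$ with supports in $\{g\mid x\}\subset\hU$ and in $G\times\{0\}\subset G\times\hX^T$. Evaluation gives a Frobenius equivariant map between them. Cover the complements of these supports by the open sets $x(\tau)\neq0$, and apply \eqref{e:lef} to every subset of $T$. We find that the stalks agree in degrees at least $-s'$, where $s'=s-O(1)$.

The truncations of $\cP_r$ and $\cP_r'$ to these degrees thus have the same trace functions over all finite fields. By the trace formula, their cohomologies have the same class. Their $j$th cohomology sheaves have weights at most $j+r$, so $H^i_c$ has weights at most $i+r$. The discarded parts contribute only when $r+i<3r-s'<-s/10-1$. In the case of $\cP'_r$ they obey the same weight bound, and so do not affect the leading part.
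\end{proof}

The trace formula gives
$$
(-1)^r\Tr\Xi_r=\gamma_\chi\sum_{g\in\Conf_rV(k)}\ \prod_{v\mid g}(\sigma_v-1),
$$
where $\gamma_\chi=\prod_{v\in A+D}(1-q_v^{-1})$ if $\chi$ is trivial, and $\gamma_\chi=0$ otherwise. Since $n\geq5$, this is $O(C^rq^{-r/2})$. Both theorems are trivial for bounded $q$, on enlarging $C$. So we may assume that $q$ is large and complete the sum, obtaining
\begin{equation}\label{e:euler}
\sum_{r<r_0}(-1)^r\Tr\Xi_r=\gamma_\chi\prod_{v\in V}\sigma_v+O\left(C^dq^{-s/8}\right).
\end{equation}

\section{Error term}\label{s:error}

\subsection{The six lines along a curve}
Let $n=5$. Fix coordinates, and shrink the set $X^\circ$ of Lemma \ref{l:six} so that $x_5\,\partial_1F\neq0$ on it. Let $\rho$ be the local system on $X^\circ$ of functions on the six lines, modulo constants. It has rank $5$ and is self-dual. Call $y\in\Mor_e$ \emph{thin} if its image misses $X^\circ$, or if the cover by the six lines becomes reducible when pulled back along $z\mapsto y(z^6)$. This is a constructible condition.

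If $y$ is not thin, then $y^*\rho$ contains no Kummer sheaf $\cL_\chi(t)$, trivial or otherwise. Indeed, the Kummer cover would be dominated by an irreducible cover of degree $6$. So $\chi^6$ would be trivial, and $\rho$ would acquire an invariant on putting $t=z^6$.

\begin{lemma}\label{l:thin}
The thin $y\in\Mor_e$ with $\lambda(y)\geq\eta$ have dimension at most $m_e-\eta$.
\end{lemma}

\begin{proof}
Evaluation at $\eta+1$ points is smooth at such $y$, which deals with the maps that miss $X^\circ$. Let $Z$ be a smooth irreducible family of the others. After an \'etale base change and shrinking $Z$, the pulled back cover of $Z\times\PP^1_z$ has a component of degree at most $3$. It gives conjugate lines $L_i$.

For a $1$-form $\xi$ on $\Phi$, the trace $\sum_iL_i^*\xi$ is a regular form on $Z\times\PP^1$. Indeed, outside codimension $2$ the normalised component is finite and flat, and maps to $\Phi$. The trace of $f\,dg$ is then $\Tr(M_f\,dM_g)$, where $M_f,M_g$ are the matrices of multiplication in a local basis. A regular $1$-form on $Z\times\PP^1$ comes from $Z$. So for each $w\in T_yZ$ the quantity
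\begin{equation}\label{e:abel}
\sum_i\xi\left(dL_i(w(z^6))\right)
\end{equation}
is independent of $z$.

At a point $P\in X^\circ$, the map $dL_i$ sends $T_PX$ onto $T_{L_i}\Phi$, which is the plane in $\bar k^5$ over $L_i$. Modulo $P$, any three of these planes become independent lines, by Lemma \ref{l:six}. Hence $\sum_idL_i:T_PX\to\bar k^5$ is non-zero. For a suitable linear form $\xi$, it follows that \eqref{e:abel} is a non-zero linear function of $w(z^6)$ for general $z$. Sections of $y^*T_X$ take arbitrary values at $\eta+1$ points. So the constancy of \eqref{e:abel} imposes at least $\eta$ conditions on $H^0(y^*T_X)$, which has dimension $m_e$.
\end{proof}

\begin{lemma}\label{l:simple}
Let $y\in\Mor_e$ have $\lambda(y)\geq0$. Restrict $\omega_{Q_{e+1}}$ along the curve $\tau\mapsto(t-\tau)y$, where $y(\tau)\in X^\circ$. Up to a shift, the result lies in degrees $0$ and $1$, and has $\cH^1\cong y^*\rho$.
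\end{lemma}

\begin{proof}
Choosing a simple root $\tau$ of $x_5$ is an \'etale operation. It lets us write $x=u+(t-\tau)\tilde y$, where $u$ is constant and $u_5=0$. Blow up $u=0$ by writing $u=\theta P$. The first three Taylor coefficients of $F(x)$ at $\tau$ are divisible by $\theta^3,\theta^2,\theta$. Divide them by these powers, and keep the other equations. This defines a scheme $Q^+$, whose components have dimension at least $m_{e+1}=m_e+2$. Its subscheme $\theta=0$ is given by
$$
F(\tilde y)=0,\qquad F(P)=\nabla F(P).\tilde y(\tau)=\nabla F(\tilde y(\tau)).P=0.
$$
Near our curve, this is the \'etale cover of $\mathbb A^1\times\Mor_e$ given by the six lines. It is smooth of dimension $m_e+1$, and so $Q^+$ is smooth along it.

Thus the projection $f$ from $Q^+$ is a finite resolution near our curve, and an isomorphism away from the smooth divisor $u=0$. We obtain an exact sequence
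$$
0\to\Ql\to f_*\Ql\to\rho\to0,
$$
with $\rho$ supported on that divisor. Its dual gives the lemma.
\end{proof}

\subsection{Treatment of the tail}
We return to arbitrary $n\geq5$.

\begin{proposition}\label{p:tail}
We have $E_1^{r_0,i}=0$ for $r_0+i>-r_0/2$.
\end{proposition}

\begin{proof}
The sheaves $\cK$ and $\cL$ come from $U$, and $\hU\to U$ is smooth. So it suffices to partition $U$ into locally closed sets $S$ such that
\begin{equation}\label{e:goal}
H^i_c(S,\omega_U\otimes\cL\otimes\cK)=0\qquad\text{for }i>-3r_0/2.
\end{equation}
By \eqref{e:codim}, this holds when $\dim S\leq\nu-3r_0/2$. By Lemma \ref{l:bad}, we need only consider regular $x=gy$. Those with $\deg g=j$ have dimension at most $\nu-(n-4)j$, and $\cK$ vanishes unless $g$ has at least $r_0$ distinct zeros. This settles the case $n\geq6$.

Let $n=5$. By Lemma \ref{l:thin} we may also assume that $y$ is not thin. Call a base point $\tau$ \emph{ordinary} if it is simple, $\tau\neq\infty$ and $y(\tau)\in X^\circ$. Write $g=h\prod_{i\leq r}(t-\tau_i)$, where the $\tau_i$ are the ordinary base points, and let $h$ have $r'$ distinct zeros. Then $r+r'\geq r_0$. We stratify so that, up to a universal homeomorphism, each $S$ is fibred over a variety of pairs $(y,h)$, with fibres $\Conf_r(V_{y,h})$. Here $V_{y,h}$ is the set of $\tau\in V\setminus\{\infty\}$ with $h(\tau)\neq0$ and $y(\tau)\in X^\circ$.

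The map $y$ has at most $\nu-2\deg g$ parameters. A zero of $h$ is either multiple or confined to a finite set depending on $y$. Hence
\begin{equation}\label{e:dimS}
\dim S\leq\nu-r-2r'.
\end{equation}

Fix $(y,h)$ and order the $\tau_i$. Apply Lemma \ref{l:model} with $\sum e_\tau\tau=A+D$, using our fixed coordinates at the ordinary points, and take the fibre over $(P,\phi)$. We obtain a smooth map from an \'etale neighbourhood of $\PConf_r(V_{y,h})\to U$ to the product of $\cM_{1,1}^r$ and the models at the zeros of $h$. On $\PConf_r$, its components at the zeros of $h$ are constant. Its $i$th component in $\cM_{1,1}$ is given by $\xi=(t-\tau_i)y/y_5$, and depends only on $\tau_i$. Moreover, $\cK$ is constant on $\PConf_r$, and $\kappa$ is a constant multiple of $\prod\tau_i$.

The dualising complex of a product is the external product of the dualising complexes. So the restriction of $\omega_U\otimes\cL$ to $\PConf_r$ is $\cF^{\boxtimes r}$ tensored with a constant complex, where $\cF$ comes from $\cM_{1,1}$ and $\cL_\chi(t)$. Applying Lemma \ref{l:model} to $(t-\tau)y$ identifies $\cF$ with the complex of Lemma \ref{l:simple}, tensored with $\cL_\chi(t)$. Since $y$ is not thin, $H^3_c(V_{y,h},\cF)=0$.

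Let $j$ be the top degree in which $\omega_U$ has a non-zero stalk. The product formula shows that $j$ is constant on each fibre, so after refining the base it is constant on $S$. By \eqref{e:supp} we have $j\leq-\nu-\dim S$. Lemma \ref{l:conf} shows that the fibres have no cohomology above degree $j+2r-r/2$. By \eqref{e:dimS}, the stratum $S$ has none above degree
$$
j+2\dim S-r/2\leq\dim S-\nu-r/2\leq-3r/2-2r'\leq-3r_0/2.
$$
This proves \eqref{e:goal}.
\end{proof}

\subsection{Conclusion of the proofs}
Put $\Xi=[R\Gamma_c(\hU^\circ,\cL)(\nu+1)]$. Consider the part of \eqref{e:ss} of weight greater than $-s/10$. By Propositions \ref{p:main} and \ref{p:tail}, it vanishes in total degree $-s/10$. So its terms of larger total degree form a spectral sequence on their own. Take its Euler characteristic, and use \eqref{e:smooth} and Deligne's bound for the weights of $H_c^*(\hU^\circ,\cL)$. We find that $\Xi$ and $\sum_{r<r_0}(-1)^r\Xi_r$ have the same leading part. Writing $\|\cdot\|$ for the sum of the absolute values of the multiplicities, we deduce that
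\begin{equation}\label{e:diff}
\Big|\Tr\Xi-\sum_{r<r_0}(-1)^r\Tr\Xi_r\Big|\leq\Big(\|\Xi\|+\sum_{r<r_0}\|\Xi_r\|\Big)q^{-s/20}.
\end{equation}

\begin{lemma}\label{l:norm}
We have $\|\Xi\|\leq C^d$, and $\|\Xi_r\|\leq C^d$ for $r<r_0$.
\end{lemma}

\begin{proof}
Over $\bar k$, choose the coordinate $t$ so that $\infty\in A$. Adjoin to $x$ a polynomial vector $c$ of degree at most $d$ with $c.x=1$. Adjoin also residues $u,u'$ on $A+D$ such that $uu'=1$ and $x|_{A+D}$ is $u$ times a fixed point of $G$. This gives a bundle of affine spaces over $\hU^\circ$, defined by $O(d)$ equations of degree at most $3$ in $O(d)$ variables. So \eqref{e:katz} bounds $\|\Xi\|$. It bounds the Betti numbers of $G$ in the same way.

Let $\psi^e$ raise all eigenvalues to the $e$th power, and let $\mu$ be the M\"obius function. Put $\pi_e=\frac1e\sum_{f\mid e}\mu(e/f)\psi^f[R\Gamma_c(V)]$. Then
$$
\sum_{r\geq0}(-z)^r\left[R\Gamma_c(\Conf_rV,\sgn\otimes W^{\otimes r})\right]=\prod_{e\geq1}\left(1-\psi^e[W]z^e\right)^{\pi_e},
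$$
since over each extension of $k$ the traces of the two sides are the same Euler product. The norm is submultiplicative, with $\|[W]\|=O(1)$ and $\|\pi_e\|=O(d)$. So the right-hand side is majorised by $\prod_e(1-Cz^e)^{-O(d)}$. Evaluating at a small constant $z$ bounds its $r$th coefficient by $C^{d+r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:jets}]
For $P\in X(k_A)$, let $M_\chi(P)$ be the sum of $\chi(\kappa(y))$ over the non-linear $y\in\Mor_d(k)$ which restrict to $P$ and $\phi$. If $P$ is generic, then $(q-1)M_\chi(P)=q^{\nu+1}\Tr\Xi$. By \eqref{e:euler}, \eqref{e:diff} and Lemma \ref{l:norm},
$$
M_\chi(P)=q^\nu\Big(\frac{\gamma_\chi}{1-q^{-1}}\prod_{v\in V}\sigma_v+O\left(C^dq^{-s/20}\right)\Big).
$$

For arbitrary $P$, Proposition \ref{p:free} shows that the non-linear maps in question form a set of dimension at most $\nu$. Its cone is open in an affine variety defined by $O(d)$ equations of degree at most $3$. So $M_\chi(P)=O(C^dq^\nu)$, by the B\'ezout bound.

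The vectors representing non-generic $P$ lie in a subvariety of $\hX^l$ of dimension at most $(n-1)l-l/4+O(1)$ and total degree at most $C^l$. To see this, choose $l/4$ indices, adjoin the coefficients of the quintic as variables, and project. A basis of $k_A$ over $k$ gives a linear change of coordinates after which these vectors are $k$-rational. So there are $O(C^dq^{(n-2)l-s})$ non-generic $P$.

We now sum over $P$, using $(1-q^{-l})\#X(k_A)=q^{(n-2)l}\sigma_A$. Since $s\gg d$, we obtain
\begin{equation}\label{e:final}
\sum_PM_\chi(P)=q^{m_d-(n-2)\deg D}\left(\mathbf 1_{\chi=1}\,c_D+O\left(C^dq^{-\delta d}\right)\right).
\end{equation}
The theorem is the case $\chi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $D=[0]+[\infty]$, and average \eqref{e:final} over $\chi$ to detect $\kappa=1$. The non-linear vectors with no common factor then contribute
$$
q^{\hat\mu}\Big(\prod_{v\neq0,\infty}\sigma_v+O\left(C^dq^{-\delta d}\right)\Big)
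$$
to $N_{a,b}(d)$, uniformly in the representatives $\mathbf a,\mathbf b$. An arbitrary non-linear vector is uniquely $gy$, where $g$ is monic, $g(0)\neq0$, and $y$ is counted as above with $\mathbf a/g(0)$ in place of $\mathbf a$. Lowering the degree by $\deg g$ lowers $\hat\mu$ by $(n-3)\deg g$, and
$$
\sum_gq^{(3-n)\deg g}=\prod_{v\neq0,\infty}\left(1-q_v^{3-n}\right)^{-1}.
$$
The terms with $\deg g=j$ total at most $q^{-j}$, so the errors and the tail of this series are acceptable. The $y$ of bounded degree contribute at most $q^{d+O(1)}$ vectors. Hence the non-linear vectors contribute $q^{\hat\mu}(\mathfrak S+O(C^dq^{-\delta d}))$.

Finally, consider the linear vectors. If the coefficients of $x$ span a large subspace, then this subspace is defined over $k$ and contains $a$ and $b$. Each such subspace carries $q^{(n-3)(d-1)}=q^{\hat\mu+2}$ vectors. The vectors whose coefficients span a smaller space change the count by at most $q^{(n-4)d+O(1)}$. This gives the term $q^2L_{a,b}$ and completes the proof.
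\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A.~Altman and S.~Kleiman, Foundations of the theory of Fano schemes. \emph{Compositio Math.} \textbf{34} (1977), 3--47.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers. \emph{Ast\'erisque} \textbf{100} (1982).

\bibitem{BGW} T.~Browning, J.~Glas and V.~Wang, Optimal sums of three cubes in $\Fq[t]$. Preprint, 2024.

\bibitem{BS} T.~Browning and W.~Sawin, Free rational curves on low degree hypersurfaces and the circle method. arXiv:1810.06882.

\bibitem{BV} T.~Browning and P.~Vishe, Rational points on cubic hypersurfaces over $\Fq(t)$. \emph{Geom. Funct. Anal.} \textbf{25} (2015), 671--732.

\bibitem{CS} I.~Coskun and J.~Starr, Rational curves on smooth cubic hypersurfaces. \emph{Int. Math. Res. Not.} (2009), 4626--4641.

\bibitem{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces. Preprint, 2025.

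\bibitem{SGA} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}. Lecture Notes in Math. \textbf{569}, Springer, 1977.

\bibitem{WeilII} P.~Deligne, La conjecture de Weil II. \emph{Publ. Math. IH\'ES} \textbf{52} (1980), 137--252.

\bibitem{Dr} V.~Drinfeld, On the Grinberg--Kazhdan formal arc theorem. arXiv:math/0203263.

\bibitem{EVW} J.~Ellenberg, A.~Venkatesh and C.~Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields. \emph{Ann. of Math.} \textbf{183} (2016), 729--786.

\bibitem{Gai} D.~Gaitsgory, Contractibility of the space of rational maps. \emph{Invent. Math.} \textbf{191} (2013), 91--196.

\bibitem{Glas} J.~Glas, Linear growth and moduli spaces of rational curves. arXiv:2505.07645.

\bibitem{GH} J.~Glas and L.~Hochfilzer, On a question of Davenport and diagonal cubic forms over $\Fq(t)$. Preprint, 2022.

\bibitem{Har} R.~Hartshorne, Complete intersections and connectedness. \emph{Amer. J. Math.} \textbf{84} (1962), 497--508.

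\bibitem{HL} M.~Hase-Liu, Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285.

\bibitem{HB} D.~R.~Heath-Brown, The density of rational points on curves and surfaces. \emph{Ann. of Math.} \textbf{155} (2002), 553--595.

\bibitem{Katz} N.~Katz, Sums of Betti numbers in arbitrary characteristic. \emph{Finite Fields Appl.} \textbf{7} (2001), 29--44.

\bibitem{Kit} N.~Kitagawa, Rational curves on cubic hypersurfaces in positive characteristic. arXiv:2604.26556.

\bibitem{LRT} B.~Lehmann, E.~Riedl and S.~Tanimoto, Non-free curves on Fano varieties. Preprint, 2023.

\bibitem{Manin} Yu.~I.~Manin, \emph{Cubic forms}, 2nd ed. North-Holland, 1986.

\bibitem{Manz} A.~M\^anz\u a\c teanu, Rational curves on cubic hypersurfaces over finite fields. \emph{Mathematika} \textbf{67} (2021). References are to arXiv:1804.05643.

\bibitem{Peyre} E.~Peyre, Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie. \emph{Acta Arith.} \textbf{152} (2012), 185--216.

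\bibitem{Sawin} W.~Sawin, The asymptotic in Waring's problem over function fields via a singular locus in the circle method. \emph{Geom. Funct. Anal.} \textbf{36} (2026), 642--706.

\end{thebibliography}

\end{document}
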